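\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}

\title{Ergodicity of generic infinite anharmonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Newtonian motion of an infinite lattice of $\nu$-dimensional oscillators, $\nu\ge 2$, with a one-body potential $U$ and a nearest neighbor pair potential $V$. We prove the ergodic hypothesis for a Baire generic pair of smooth, or of entire, potentials: in every lattice dimension and at every temperature, each tempered pure phase is ergodic and weakly mixing under the time evolution. More generally, in any tempered Gibbs state the only eigenfunctions of the dynamics are the observables at infinity. No noise is added and no scaling limit is taken.
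\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}
\label{sec:1}

This paper concerns the long time behavior of an infinite classical crystal at thermal equilibrium. Each site $i\in\bb Z^d$, $d\ge1$, carries an oscillator of unit mass, with position and momentum $(q_i,p_i)\in\bb R^\nu\times\bb R^\nu$. The motion is generated by the formal Hamiltonian
\[
H(q,p)=\sum_{i\in\bb Z^d}\bigg\{\frac{|p_i|^2}{2}+U(q_i)\bigg\}+\sum_{\{i,j\}:|i-j|=1}V(q_i-q_j)\;.
\]

The construction of this motion goes back to \cite{LLL,MPP}. For polynomial potentials, Butt\`a and Marchioro \cite{BM} control the growth of the local energy under a condition relating the degrees to $d$. Continuing \cite{MPPT,BCDM}, they also show that at equilibrium a perturbation travels at most a distance $t\log^\alpha t$ in a time $t$. They regard their estimates as a preparation for the study of the asymptotic behavior in time. The first question about that behavior is the ergodic hypothesis: is the time average of an observable equal to its Gibbs average?

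The answer is known to be positive for some exactly solvable systems: harmonic crystals under a spectral condition \cite{LL}, the ideal gas \cite{VS}, and hard rods \cite{AGL}. For interactions which are not solvable, ergodic properties have been obtained after adding a conservative noise to the equations \cite{OVY,FFL,LO}. In \cite{CLO} the noise acting on a harmonic chain is replaced by an external chaotic force, which becomes faster as the system grows. For the isolated anharmonic crystal there are structural results, such as the conservation of specific energy and entropy \cite{PR}. We know of no published proof that the infinite dynamics of a nonintegrable crystal is ergodic, for any choice of the potentials.

Here we prove that ergodicity is the generic situation. Let $\nu\ge2$, and complete the set of confining even polynomial potentials with respect to local uniform convergence, either with all derivatives on $\bb R^\nu$ or in the complex domain. For a residual set of pairs $(U,V)$ in either space, every tempered pure phase is ergodic and weakly mixing. The same residual set works for all dimensions and temperatures. We assume neither uniqueness of the Gibbs state nor any decay of its correlations. This contrasts with the case of finitely many degrees of freedom, where a generic smooth Hamiltonian is not ergodic \cite{MM}.

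As in the category theorems of \cite{OU,KMS}, it suffices to achieve approximate ergodicity by a small change of the system. We add to $U$ two symmetric wells far from the origin, which trap a small fraction of the oscillators. One coordinate of a trapped oscillator moves freely and acts as a clock: it opens and closes thin barriers in the way of another coordinate. For a very long time the resulting velocity reversals look like independent coin tosses, whatever the rest of the crystal does. Since this holds in both directions of time, a conserved quantity must be almost insensitive to such reversals. Commutators then carry this symmetry from the trapped oscillators to the others.

Several ingredients have classical sources. Randomness is drawn from a fine grating by the method of arbitrary functions \cite{H}, and small scatterers produce a jump process as in the Lorentz gas \cite{G}. The joint use of forward and backward martingales is modeled on \cite{LZ}. The commutator argument is inspired by those for oscillator networks coupled to heat baths \cite{EPR,CE}. The passage from symmetry in the momenta to the Gibbs property follows the idea of \cite{OVY,FFL}.

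The result has the usual limitations of a category theorem. It does not decide ergodicity for a given potential, in particular for the polynomials of \cite{BM}, and the potentials we construct oscillate rapidly at large amplitudes. The proof uses $\nu\ge2$, the presence of $U$, and potentials which are not rotation invariant. We prove neither strong mixing nor the classification of all stationary states of finite specific entropy.

\section{Notation and statement of the results}
\label{sec:2}

A configuration is a sequence $x=\{x_i\}_{i\in\bb Z^d}=\{(q_i,p_i)\}_{i\in\bb Z^d}$, and $\mc X$ is the space of configurations with the product topology. We write $|i|$ for the $\ell^1$ norm on $\bb Z^d$ and set $\Lambda_k=\{-k,\dots,k\}^d$. The components of $\xi\in\bb R^\nu$ are $\xi^1,\dots,\xi^\nu$. For an index $a=(i,\alpha)$ we abbreviate $q_a=q_i^\alpha$ and $p_a=p_i^\alpha$. The equations of motion are
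\begin{equation}
\label{eq}
\dot q_i=p_i\;,\qquad \dot p_i=F_i(x):=-\nabla U(q_i)-\sum_{j:|j-i|=1}\nabla V(q_i-q_j)\;,\qquad i\in\bb Z^d\;.
\end{equation}

Let $\mc P_\infty$ be the set of pairs $(U,V)$ of even, real, $C^\infty$ functions on $\bb R^\nu$ such that
\begin{equation}
\label{low}
U(\xi)\ge|\xi|^2\;,\qquad V(\xi)\ge0\;,
\end{equation}
with the topology of local uniform convergence of all derivatives. Let $\mc P_{\rm ent}$ be the set of those pairs which extend to entire functions on $\bb C^\nu$, with the topology of local uniform convergence on $\bb C^\nu$. Both are closed subsets of Fr\'echet spaces. Hence in both of them a \emph{residual} set, i.e., one containing a countable intersection of dense open sets, is dense. The inclusion $\mc P_{\rm ent}\to\mc P_\infty$ is continuous. The letter $\mc P$ stands for either space.

A \emph{Gibbs state} at inverse temperature $\beta>0$ is a probability $\omega$ on $\mc X$ which satisfies the DLR equations. This means that, given the configuration outside a finite set $\Lambda$, the law of $x_\Lambda$ has a density proportional to $\rme^{-\beta H_\Lambda}$, where $H_\Lambda$ collects the terms of $H$ involving $\Lambda$. In particular the $p_a$ are i.i.d.\ Gaussian variables, independent of the positions. We denote by $\mc G_n(U,V)$ the set of Gibbs states for which
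\begin{equation}
\label{temp}
\frac1n\le\beta\le n\;,\qquad \omega\big(\rme^{|q_i|^2/n}\big)\le n(1+|i|)^n\quad\forall\,i\in\bb Z^d\;.
\end{equation}
These sets increase with $n$, and their elements are called \emph{tempered}. This is weaker than the superstability estimate assumed in \cite{BM}.

Tempered Gibbs states exist for all $(U,V)\in\mc P_\infty$ and $\beta>0$. Indeed, consider the torus of even side $L$. The chessboard estimate for reflections through sites \cite{B} bounds the probability of $\{|q_0|\ge r\}$ by the power $L^{-d}$ of the probability that $|q_i|\ge r$ at all the sites with even coordinates. By \eqref{low}, and since the partition function is at least $c^{L^d}$ for some $c>0$, this bound is at most $C\exp(-2^{-d-1}\beta r^2)$. Every limit point as $L\to\infty$ is therefore tempered.

Let $\mc T$ be the tail $\sigma$-algebra of $\mc X$. A Gibbs state is a \emph{pure phase} if it is trivial on $\mc T$, and every Gibbs state is a mixture of pure phases \cite{Ge}. Almost all the pure components of a state in $\mc G_n$ are tempered, because $\sum_i(1+|i|)^{-n-d-1}\rme^{|q_i|^2/n}$ is integrable.

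We call a global solution to \eqref{eq} \emph{tempered} if
\[
\sup_{i\in\bb Z^d}\,\sup_{|t|\le T}\frac{|q_i(t)|^2}{\log(\rme+|i|)}<\infty\qquad\forall\,T>0\;,
\]
and we denote by $\mc X_0$ the set of initial data of tempered solutions. The first theorem provides the dynamics. It is a simple variant of the results in \cite{LLL,BM}.

\begin{theorem}
\label{t:1}
The pairs $(U,V)$ such that
\begin{equation}
\label{hess}
\sup_{|\xi|\le r}\big(\|D^2U(\xi)\|+\|D^2V(\xi)\|\big)<\rme^r\quad\text{for infinitely many }r\in\bb N
\end{equation}
form a residual subset of $\mc P$. For any such pair, each $x\in\mc X_0$ is the initial datum of a unique tempered solution $t\mapsto\Phi_t(x)$, and $\Phi_t$ is a Borel flow on $\mc X_0$. Every tempered Gibbs state is concentrated on $\mc X_0$ and is invariant under $\Phi_t$.
\end{theorem}

We write $\Phi_tg=g\circ\Phi_t$. Our main result is the following.

\begin{theorem}
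\label{t:2}
Let $\nu\ge2$. There is a residual set of pairs $(U,V)\in\mc P$, all satisfying \eqref{hess}, such that the following holds for every $d\ge1$, every $\beta>0$, and every tempered Gibbs state $\omega$. If $\lambda\in\bb R$ and $g\in L^2(\omega)\setminus\{0\}$ satisfy
\begin{equation}
\label{eig}
\Phi_tg=\rme^{\rmi\lambda t}g\qquad\forall\,t\in\bb R\;,
\end{equation}
then $\lambda=0$ and $g$ is almost surely equal to a $\mc T$-measurable function. Conversely, every $\mc T$-measurable function is invariant. In particular, $\omega$ is ergodic under $\Phi_t$ if and only if it is a pure phase, and in that case it is weakly mixing.
\end{theorem}

Thus the decomposition of a Gibbs state into pure phases is also its ergodic decomposition in time. By the theorems of Birkhoff and of Koopman and von Neumann, in a tempered pure phase we have, for all $f,g\in L^2(\omega)$,
\begin{gather}
\lim_{T\to\infty}\frac1T\int_0^T\!f(\Phi_t(x))\,\rmd t=\omega(f)\qquad\text{for $\omega$-almost every $x$}\;,\notag\\
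\label{wm}
\lim_{T\to\infty}\frac1T\int_0^T\!\big|\omega(g\,\Phi_tf)-\omega(g)\,\omega(f)\big|\,\rmd t=0\;.
\end{gather}
When $g$ is a probability density, \eqref{wm} expresses return to equilibrium: the expectation of $f$ in the perturbed state $g\omega$ tends to $\omega(f)$ along a set of times of density one. The estimates of \cite{MPPT,BCDM,BM} concern observables whose distance grows faster than $t$. Here they stay at a fixed distance.

In what follows, $C$ and $c$ are positive constants which need not be the same at each occurrence. Their relevant dependence on the parameters is indicated in each section.

\section{Proof of Theorem \ref{t:1}}
\label{sec:3}

We begin with an approximation property, which will be used again in the next section.

\begin{lemma}
\label{l:pol}
Every $(U,V)\in\mc P_\infty$ is the limit in $\mc P_\infty$ of pairs of polynomials. Suppose moreover that, on the real ball $|\xi|\le3r$, the functions $U,V$ coincide with entire functions $\tilde U,\tilde V$. Then the polynomials can be chosen to converge also to $\tilde U,\tilde V$, uniformly on the complex ball $|\xi|\le r$.
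\end{lemma}

\begin{proof}
We treat $U$, the case of $V$ being the same. For the first statement take $\tilde U=0$ and disregard the complex ball. Fix $S>3r$, and let $u$ be the product of $U-\tilde U$ with an even, smooth, compactly supported function equal to $1$ on $|\xi|\le2S$. Let $u_\tau$ be the convolution of $u$ with the Gaussian density of variance $\tau$. It is even and entire, and as $\tau\to0$ it converges to $u$ on $\bb R^\nu$ with all derivatives. It converges to $0$ on the complex ball, because $\operatorname{Re}\sum_\alpha(\xi^\alpha-\eta^\alpha)^2\ge3r^2$ for complex $|\xi|\le r$ and real $|\eta|\ge3r$.

Replace $\tilde U+u_\tau$ by a Taylor polynomial of high degree and add a small constant, so that \eqref{low} holds for $|\xi|\le2S$. Then add $(\xi\cdot\xi/2S^2)^k$ with $k$ large. This term is negligible, with any given number of derivatives, for $|\xi|\le S$, and it enforces \eqref{low} for real $|\xi|\ge2S$. Since $S$ is arbitrary, the lemma follows.
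\end{proof}

In particular, polynomial pairs are dense in both spaces. They satisfy \eqref{hess}, which defines a countable intersection of open sets. Hence \eqref{hess} is residual.

Assume \eqref{hess}, and let $x(t)$, $x'(t)$ be tempered solutions with the same initial datum. Fix $i$ and $T$, take a large $r$ as in \eqref{hess}, and set $m=\lceil\rme^r\rceil$. For $|t|\le T$ and $|j-i|\le m$, both positions at $j$ are bounded by $C\sqrt r\le r/2$. Therefore $u_k(t)=\max_{|j-i|\le k}|q_j(t)-q_j'(t)|$ satisfies
\[
u_k(t)\le C\rme^r\int_0^t\!(t-s)\,u_{k+1}(s)\,\rmd s\;,\qquad k<m\;,\quad 0\le t\le T\;.
\]
By iteration,
\begin{equation}
\label{iter}
u_0(t)\le r\,\frac{(C\rme^rT^2)^m}{(2m)!}\;,
\end{equation}
which vanishes as $r\to\infty$. Negative times are treated in the same way, and uniqueness is proved. Tempered solutions form a Borel subset of $C(\bb R;\mc X)$, invariant under time shifts, on which evaluation at $t=0$ is injective. By the Lusin--Souslin theorem, $\mc X_0$ and the flow $\Phi_t$ are Borel.

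For existence we use compactness. An \emph{equilibrium process of class $n$} for $(U,V)$ is a stationary random solution to \eqref{eq} whose law at a fixed time belongs to $\mc G_n(U,V)$. This notion does not require \eqref{hess}.

\begin{lemma}
\label{l:comp}
Let $(U_k,V_k)\to(U,V)$ in $\mc P_\infty$. Let $x^k(t)$ be stationary processes with continuous paths and one-time laws in $\mc G_n(U_k,V_k)$, which solve the equations of motion for $(U_k,V_k)$ at the sites of $\Lambda_k$. Then a subsequence converges in law to an equilibrium process of class $n$ for $(U,V)$. Moreover, the paths of any equilibrium process are almost surely tempered.
\end{lemma}

\begin{proof}
At a site where the equations hold, $\sup_{|t|\le T}|q_i(t)|\le|q_i(0)|+\int_{-T}^T|p_i(t)|\,\rmd t$. By stationarity, \eqref{temp}, and Jensen's inequality,
\begin{equation}
\label{sup}
\bb E\exp\Big(c\sup_{|t|\le T}|q_i(t)|^2\Big)\le C(1+|i|)^n\;,
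\end{equation}
with $c,C$ depending only on $n,T,\nu$. The last assertion follows from the Borel--Cantelli lemma.

The forces are locally bounded uniformly in $k$, so \eqref{sup} also gives tightness in $C(\bb R;\mc X)$. Take a subsequence along which the laws and the inverse temperatures converge. The limit is stationary, solves \eqref{eq}, and satisfies \eqref{temp}. By \eqref{low} and dominated convergence, the DLR kernels are jointly continuous in the potentials, in $\beta$, and in the boundary condition. Hence the one-time law of the limit is a Gibbs state.
\end{proof}

Given $\omega\in\mc G_n(U,V)$, let the oscillators in $\Lambda_k$ evolve while the others are kept frozen. By the DLR equations and Liouville's theorem, this evolution preserves $\omega$. Lemma \ref{l:comp} yields an equilibrium process with one-time law $\omega$, and by uniqueness it has the form $\Phi_t(x(0))$. Theorem \ref{t:1} is proved.

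\section{Proof of Theorem \ref{t:2}}
\label{sec:4}

Since a countable intersection of residual sets is residual, we may fix $d$. For two indices $a\ne b$, let
\[
\mc R_{ab}=p_b\,\partial_{p_a}-p_a\,\partial_{p_b}\;.
\]
For each $m$, choose a countable set of smooth, compactly supported functions of $x_{\Lambda_m}$ which approximates every such function in the $C^1$ norm, with supports in a fixed compact set. Let $\mc F$ be the countable family of all the functions $\mc R_{ab}G$, where $m\in\bb N$, $G$ belongs to this set, and $a,b$ are indices in $\Lambda_m$.

For $n\in\bb N$ and $f\in\mc F$, let $\mc N_{n,f}$ be the set of $(U,V)\in\mc P_\infty$ for which there are $\lambda\in[-n,n]$ and an equilibrium process of class $n$ such that
\begin{equation}
\label{bad}
\bb E\,\bigg|\frac1T\int_0^T\!\rme^{-\rmi\lambda t}f(x(t))\,\rmd t\bigg|^2\ge\frac1n\qquad\forall\,T>0\;.
\end{equation}
By Lemma \ref{l:comp}, $\mc N_{n,f}$ is closed. When \eqref{hess} holds, let $\Pi_\lambda$ be the orthogonal projection of $L^2(\omega)$ onto the solutions to \eqref{eig}. The time average in \eqref{bad} has projection $\Pi_\lambda f$, and converges to $\Pi_\lambda f$ by the mean ergodic theorem. In this case, therefore,
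\begin{equation}
\label{bad2}
\eqref{bad}\iff\|\Pi_\lambda f\|_{L^2(\omega)}^2\ge\frac1n\;.
\end{equation}

Let $e_1,\dots,e_\nu$ be the canonical basis of $\bb R^\nu$, and define
\[
\ell_1=e_1\;,\quad \ell_\alpha=e_1+e_\alpha\ \ (\alpha\ge2)\;,\qquad \psi(u)=\rme^{-u^2}\;,\qquad \Psi(\xi)=\sum_{\alpha=1}^\nu\psi(\ell_\alpha\cdot\xi)\;.
\]
The main step, proved in Section \ref{sec:5}, is the following.

\begin{proposition}
\label{p:main}
Let $\nu\ge2$, $n\in\bb N$, and $f\in\mc F$. For any pair of polynomials $(P,P')\in\mc P_\infty$, any $\varepsilon>0$, and any $R\ge2$, there is a pair $(U,V)\in\mc P_\infty\setminus\mc N_{n,f}$ which coincides with $(P+\varepsilon\Psi,P'+\varepsilon\Psi)$ on the ball $|\xi|\le R-1$.
\end{proposition}

Polynomial pairs being dense, this shows that $\mc N_{n,f}$ is nowhere dense in $\mc P_\infty$. Now consider a nonempty open subset of $\mc P_{\rm ent}$. It contains a polynomial pair $(P,P')$, together with all the pairs close enough to it on some complex ball $|\xi|\le r$. Apply the proposition with $\varepsilon$ small and $R\ge3r+1$, and then Lemma \ref{l:pol}. Since $\mc N_{n,f}$ is closed in $\mc P_\infty$, we obtain a polynomial pair in the given open set and outside $\mc N_{n,f}$. Hence the closed set $\mc N_{n,f}\cap\mc P_{\rm ent}$ is nowhere dense in $\mc P_{\rm ent}$.

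Consequently, the pairs which satisfy \eqref{hess} and belong to no $\mc N_{n,f}$ are residual in $\mc P$. Fix such a pair, a tempered Gibbs state $\omega$, and a solution $g$ to \eqref{eig}. By \eqref{bad2} for all large $n$, we have $\Pi_\lambda f=0$ for every $f\in\mc F$. Thus $\omega(\bar g\,\mc R_{ab}G)=0$ for all $m$, all $a,b$ in $\Lambda_m$, and all smooth, compactly supported $G(x_{\Lambda_m})$.

It follows that the conditional expectations $g_m=\omega(g\,|\,x_{\Lambda_m})$, and hence their limit $g$, are invariant under the rotations of the plane $(p_a,p_b)$. So $g$ depends on these two variables only through $p_a^2+p_b^2$, and is invariant under their exchange. Given the positions, the $p_a$ are i.i.d. By the Hewitt--Savage zero-one law, $g$ is a function of the positions alone.

Now let $a=(i,\alpha)$ with $i\in\Lambda_{m-1}$, and let $G=p_a\,u(q_{\Lambda_m})$ with $u$ smooth and compactly supported. Its derivative along the flow, $\dot G=p_a\sum_bp_b\,\partial_{q_b}u+F_au$, belongs to $L^2(\omega)$. We have $\omega(\bar g\,\Phi_tG)=\rme^{\rmi\lambda t}\omega(\bar g\,G)=0$, and therefore $\omega(\bar g\,\dot G)=0$. Integrating over the momenta,
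\[
\omega\big(\bar g_m\,(\partial_{q_a}u+\beta F_au)\big)=0\;.
\]
By the DLR equations, the density of $x_{\Lambda_m}$ is $\rme^{-\beta H_{\{i\}}}$ times a positive function which does not depend on $x_i$. The last identity thus says that $g_m$ does not depend on $q_a$. Letting $m\to\infty$, we find that for every $k$ the function $g$ is almost surely equal to a function of the configuration outside $\Lambda_k$. Hence it is almost surely equal to a $\mc T$-measurable function.

Conversely, if $B\in\mc T$ and $\omega(B)>0$, then $\omega(\,\cdot\,|B)$ is a tempered Gibbs state. It is invariant by Theorem \ref{t:1}, so $B$ is invariant up to null sets. In particular $\lambda=0$ in \eqref{eig}. This proves Theorem \ref{t:2}, given Proposition \ref{p:main}.

\section{Proof of Proposition \ref{p:main}}
\label{sec:5}

We fix $n$, $P$, $P'$, $\varepsilon$, $R$, and $f=\mc R_{ab}G_0$, with $G_0$ a function of $x_{\Lambda_m}$. We shall construct one potential $V$ and a sequence $U_T$, $T\in\bb N$, and prove that $(U_T,V)\notin\mc N_{n,f}$ for some large $T$. In this section the constants never depend on $T$, on $\lambda\in[-n,n]$, or on the state $\omega\in\mc G_n(U_T,V)$.

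\subsection{The potentials}
Consider the cubes
\[
D_0=(-R,R)^\nu\;,\qquad D_\pm=\pm10R\,e_1+(-1,1)^\nu\;.
\]
We choose $V$ smooth, even, nonnegative, and compactly supported, with
\begin{equation}
\label{V}
V=P'+\varepsilon\Psi\ \text{ on }D_0-D_0\;,\qquad V(\xi)=\varepsilon\psi(\xi^1)\ \text{ on }D_\pm-D_0\;.
\end{equation}
Let $\phi(u)=1/(1-u^2)$ for $|u|<1$. Let $\phi_0\ge0$ be smooth and even on $(-R,R)$, vanishing for $|u|\le R-1$ and diverging as $|u|\to R$. Define
\begin{equation}
\label{Ustar}
U_*(\xi)=\begin{cases}P(\xi)+\varepsilon\Psi(\xi)+\sum_\alpha\phi_0(\xi^\alpha)&\text{on }D_0\;,\\ A+\phi(\xi^1\mp10R)+\sum_{\alpha\ge2}\phi(\xi^\alpha)&\text{on }D_\pm\;,\\ +\infty&\text{elsewhere}\;.\end{cases}
\end{equation}
The constant $A\ge\sup_{D_\pm}|\xi|^2$ does not depend on $T$ and will be fixed in Subsection \ref{sec:5.5}. We set
\begin{equation}
\label{UT}
U_T=\Theta(U_*)+U_{\rm out}+W\;,
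\end{equation}
and now describe the three terms, which are smooth, even, and nonnegative.

The function $U_{\rm out}$ does not depend on $T$. It vanishes on a ball containing the three cubes and equals $|\xi|^2$ outside a larger ball.

Let $E_i=|p_i|^2/2+U_T(q_i)$. Since $\nabla V$ is bounded, along any solution $|\frac{\rmd}{\rmd t}\sqrt{E_i}|\le C_1$, with $C_1$ depending only on $V$ and $d$. Hence
\begin{equation}
\label{en}
E_i(0)\le T^2\quad\Longrightarrow\quad E_i(t)\le E:=\big(T+C_1(T+1)\big)^2\quad\forall\,t\in[0,T+1]\;.
\end{equation}
We take $\Theta$ smooth and nondecreasing, with $\Theta(u)=u$ for $u\le E+1$, and constant on $[E+2,+\infty]$. An oscillator satisfying \eqref{en} stays in one of the three cubes, in a region where $U_T=U_*+W$. Let $K=K(T)\ge1$ be a bound for its speed and for the total force acting on it, the term $-\nabla W$ excluded. We put
\begin{equation}
\label{par}
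h=\frac1{TK}\;,\qquad\delta=\frac hT\;,\qquad s=\frac\delta{2K}\;,\qquad N=\Big\lfloor\frac Ts\Big\rfloor+1\;.
\end{equation}

The last term is a comb of thin barriers in the coordinate $\xi^1$, switched on and off by the coordinate $\xi^\nu$. Let $\gamma$ be the indicator function of the grating $\{y\colon\operatorname{dist}(My,\bb Z)<h/2\}$. Let $\gamma_w$ be smooth, even, and periodic, with values in $[0,1]$, and equal to $\gamma$ at distance larger than $w$ from the discontinuities of $\gamma$. Then
\begin{equation}
\label{W}
W(\xi)=(E+1)\,\chi(\xi)\,\gamma_w(\xi^\nu)\sum_{k\in\bb Z}\varpi\Big(\frac{\xi^1-kh}w\Big)\;.
\end{equation}
Here $\chi\ge0$ is a smooth even cutoff with compact support, equal to $1$ on $D_\pm$ and to $0$ on $D_0$. The bump $\varpi$ is smooth, even, and supported in $[-1,1]$, with $\varpi(0)=1$ and $\varpi'<0$ on $(0,1)$. The number $M$ is given by Lemma \ref{l:clock} below.

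The width $w$ is chosen last. We shall meet finitely many quantities, denoted by $o_w$, which depend only on $T$ and $w$ and vanish as $w\to0$ for fixed $T$. The ratios $w/h$ and $w/(\delta s)$ are among them. We take $w$ so small that each of them is at most $1/(NT)$.

For large $T$, the pair $(U_T,V)$ belongs to $\mc P_\infty$ and coincides with $(P+\varepsilon\Psi,P'+\varepsilon\Psi)$ on $|\xi|\le R-1$. Its Hessians are bounded, so Theorem \ref{t:1} applies. Since $V$ is bounded, for $\omega\in\mc G_n(U_T,V)$ the conditional density of $x_i$ given all the other oscillators satisfies
\begin{equation}
\label{cond}
c\,\rme^{-\beta E_i}\le\omega\big(x_i\,\big|\,x_j,\ j\ne i\big)\le C\,\rme^{-\beta E_i}\;,
\end{equation}
with constants which are also independent of $A$.

\subsection{The clock}
Let $Y(t)$ be the solution to $\ddot Y=-\phi'(Y)$ with initial datum $(y,\eta)\in(-1,1)\times\bb R$. Let $\mu$ be the probability on these data with density proportional to $\exp[-(\eta^2/2+\phi(y))/n]$. It is invariant under this motion.

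\begin{lemma}
\label{l:clock}
Given $T,s>0$ and $h\in(0,1)$, there is $M$ with the following property. For all times $t_1<\dots<t_l$ in $[0,T]$ with $t_{j+1}-t_j\ge s$, and all $\kappa_1,\dots,\kappa_l\in\{0,1\}$,
\[
\mu\big(\gamma(Y(t_j))=\kappa_j\ \ \forall\,j\le l\big)\le2\prod_{j=1}^lh^{\kappa_j}(1-h)^{1-\kappa_j}\;.
\]
\end{lemma}

\begin{proof}
Otherwise the inequality fails along a sequence $M\to\infty$, with $l$ and the $\kappa_j$ fixed, and with times $t_j^M$ converging to distinct limits $t_j$. For a contradiction it is enough to show that the law of $(MY(t_j^M))_{j\le l}$ modulo $\bb Z^l$ tends to the uniform one. By Weyl's criterion we must prove that
\begin{equation}
\label{weyl}
\int\rme^{2\pi\rmi MS_M}\,\rmd\mu\to0\;,\qquad S_M=\sum_jk_jY(t_j^M)\;,
\end{equation}
for each $k\in\bb Z^l\setminus\{0\}$. As functions of $(y,\eta)$, the $S_M$ converge locally, with all derivatives, to the real analytic function $S=\sum_jk_jY(t_j)$.

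We claim that $S$ is not constant. The frequency $\Omega$ of an orbit depends continuously on its energy, and diverges with it because $\phi$ is convex on a bounded interval. The function $u\mapsto\sum_jk_j\rme^{\rmi ut_j}$ is analytic and not identically zero, so it has countably many zeros. We can therefore choose an orbit $Y(t)=\sum_{r\in\bb Z}c_r\rme^{\rmi r\Omega t}$, not reduced to a point, such that $\sum_jk_j\rme^{\rmi r\Omega t_j}\ne0$ for all $r\ne0$. Along this orbit $S$ has Fourier coefficients $c_r\sum_jk_j\rme^{\rmi r\Omega t_j}$, and the claim follows.

By analyticity, $\nabla S\ne0$ almost everywhere. Approximate the density of $\mu$ in $L^1$ by smooth functions with compact support in $\{\nabla S\ne0\}$. One integration by parts then gives \eqref{weyl}.
\end{proof}

\subsection{The effective noise}
Fix a cube $\Lambda=\Lambda_{k_0}$. A \emph{pattern} is a map $\sigma\colon\Lambda_{k_0+1}\to\{0,+,-\}$ such that no two adjacent sites both have a nonzero label. We fix a pattern, and denote by $\one_\sigma$ the indicator of the event that $q_i\in D_{\sigma_i}$ for all $i\in\Lambda_{k_0+1}$. In this subsection the constants may depend on $\Lambda$.

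A site with $\sigma_i\ne0$ is called \emph{trapped}. For such a site we write $(z_i,\zeta_i)=(q_i^1,p_i^1)$, and we call $(q_i^\nu,p_i^\nu)$ its \emph{clock}. By \eqref{V} and \eqref{Ustar}, as long as \eqref{en} holds in $\Lambda_{k_0+1}$, the clock of a trapped site in $\Lambda$ is coupled to the other variables only through $W$.

The intervals $|z-kh|\le w$, $k\in\bb Z$, are the \emph{layers}. A \emph{passage} of a trapped site is a maximal time interval during which $z_i$ is in a layer. The intervals of $[0,T]$ between passages are its \emph{flights}. A passage is \emph{clean} if, when it starts, $|\zeta_i|\ge\delta$ and $q_i^\nu$ is at distance larger than $\sqrt w$ from the discontinuities of $\gamma$. The value $\kappa\in\{0,1\}$ of $\gamma(q_i^\nu)$ at that time is the \emph{outcome} of the passage. Assuming \eqref{en}, we record three elementary facts.

\smallskip
(a) \emph{A clean passage lasts a time $o_w$, exerts no force on the clock, and changes $\zeta_i$ into $(1-2\kappa)\zeta_i$, up to an error $o_w$.}

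Indeed, for a time $\sqrt w/2K$ the clock stays in an interval where $\gamma_w=\kappa$. Measuring $z_i-kh$ and time in units of $w$, the equation for $z_i$ becomes $Z''=-\kappa(E+1)\varpi'(Z)+O(Kw)$. The incoming kinetic energy lies in the compact interval $[\delta^2/2,E]$. Without the error term, the particle crosses the layer freely if $\kappa=0$. If $\kappa=1$ it is reflected at a point where $\varpi'\ne0$. In both cases it leaves transversally after a bounded rescaled time. Continuous dependence gives (a).

\smallskip
(b) \emph{After the end of a clean passage, no passage starts for a time $s$.}

The exit speed is at least $\delta/2$, so reversing it takes a time at least $\delta/2K=s$. Reaching the next layer takes at least $(h-2w)/K\ge s$. In particular, at most $N$ consecutive clean passages start in $[0,T]$.

\smallskip
(c) \emph{Let $\theta\in(0,1)$, and let $T$ be large depending on $\theta$. If $\theta\le|\zeta_i|\le1/\theta$ at some time of a flight, endpoints included, then $z_i$ is monotone on this flight, which lasts at most $2h/\theta$. Unless it is the first or the last one, it covers the distance $h-2w$ and lasts at least $\theta h/4$.}

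This holds because over a distance $h$ the quantity $\zeta_i^2$ changes by at most $2Kh=2/T$. In particular there are at most $C_\theta T/h$ such flights.

\smallskip
Let $\mc B$ be the set of initial data in $\mc X_0$ such that $E_i\le T^2$ for all $i\in\Lambda_{k_0+1}$ and such that, if $\one_\sigma=1$, the trapped sites of $\Lambda$ satisfy the following conditions:
\begin{itemize}
\item[(i)] none is in a layer at time $0$ or $T$, and no two are in layers at the same time of $[0,T]$;
\item[(ii)] all their passages starting in $[0,T]$ are clean.
\end{itemize}
On $\mc B$, the function $\one_\sigma(\Phi_t(x))$ is constant for $t\in[0,T]$.

\begin{lemma}
\label{l:coin}
For $\omega\in\mc G_n(U_T,V)$ we have $\omega(\mc B)\ge1-C/T$. Moreover, let $i\in\Lambda$ be trapped, and let $t_l$ and $\kappa_l$ be the starting times and the outcomes of its passages in $[0,T]$. Let $\varphi(t,x)$ be a bounded measurable function which does not depend on the clock of $i$ and vanishes unless $\theta\le|\zeta_i|\le1/\theta$. Then, for $T$ large depending on $\theta$,
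\begin{equation}
\label{mart}
\omega\bigg(\one_{\mc B}\one_\sigma\Big|\sum_l(\kappa_l-h)\,\varphi(t_l,x(t_l))\Big|^2\bigg)\le C_\theta\|\varphi\|_\infty^2\,T\;.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cond} and \eqref{low}, the energy condition fails with probability at most $C\rme^{-T^2/2n}$. From now on we assume that it holds and that $\one_\sigma=1$.

A site is in a layer at a given time with probability at most $Cw/h$. If two sites are in layers simultaneously, both stay within $2w$ of $h\bb Z$ for a time $w/K$. By stationarity and Markov's inequality for the occupation time, this has probability at most $C(T+1)(w/h)^2K/w\le Co_w$. This settles (i).

If (ii) fails at the site $i$, consider its first passage which is not clean. Suppose that it starts at time $t$ with $|\zeta_i|<\delta$. By (b), the site is outside the layers during $(t-s,t)\cap[0,T]$. During this interval it therefore belongs to the set
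\[
\big\{|\zeta_i|\le2\delta\,,\ \operatorname{dist}(z_i,h\bb Z)\le3\delta s\big\}\;,
\]
whose measure is at most $C\delta^2s/h$. Either the site is in this set at time $0$, or it spends a time $s$ in it. By \eqref{par}, the probability is at most $CT\delta^2/h\le C/T$.

For the remaining estimates we fix all the initial data except the clock of $i$, with $z_i(0)$ outside the layers. By \eqref{cond} and \eqref{Ustar}, on the event under consideration $\omega$ is dominated by $C\,\mu\otimes\omega'$, where $\mu$ is the law of the clock introduced above and $\omega'$ is a probability on the other data. It is thus enough to estimate with respect to $\mu$, uniformly in the other data. We consider only those clocks for which the datum belongs to $\mc X_0$ and satisfies the energy condition.

The key observation is that the rest of the crystal feels the clock only through the outcomes. Take two clocks for which the first $l$ passages are clean and have the same outcomes. We claim that all the other variables coincide in the two solutions until the next passage starts, or until time $T$. Before the first passage, these variables solve a closed system in which $W(q_i)$ is absent. From the start of the $j$-th passage to the start of the next one, they solve the closed system in which $\gamma_w(q_i^\nu)$ is replaced by $\kappa_j$. The forces in these systems are uniformly Lipschitz on the regions visited, so the iteration \eqref{iter} proves the claim by induction on $j$.

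Consequently $t_{l+1}$ and $\varphi(t_{l+1},x(t_{l+1}))$ are functions of the word $(\kappa_1,\dots,\kappa_l)$. Also, by (a), up to the time $t_{l+1}$ the clock follows the free motion $Y(t)$.

There are at most $2^{N+1}$ words. For each of them, by the invariance of $\mu$, the probability that $Y(t_{l+1})$ is within $\sqrt w$ of a discontinuity of $\gamma$ is at most $CM\sqrt w$. The second way in which a passage can fail to be clean has thus probability at most $C2^NM\sqrt w\le Co_w$. The bound on $\omega(\mc B)$ follows.

Call a word \emph{complete} if it is the whole sequence of outcomes in $[0,T]$ for some clock whose passages are all clean. By the claim, no complete word is a proper prefix of another one. By (b) and Lemma \ref{l:clock}, the set of clocks producing a given complete word has measure at most twice the probability of that word for i.i.d.\ Bernoulli variables $\tilde\kappa_1,\tilde\kappa_2,\dots$ of mean $h$.

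If $(\tilde\kappa_1,\dots,\tilde\kappa_{l-1})$ is a proper prefix of a complete word, let $\varphi_l$ be the corresponding value of $\varphi(t_l,x(t_l))$. Otherwise let $\varphi_l=0$. Then the $\mu$-integral of the square in \eqref{mart} is at most
\[
2\,\bb E\,\Big|\sum_{l\le N}(\tilde\kappa_l-h)\varphi_l\Big|^2=2h(1-h)\,\bb E\sum_{l\le N}|\varphi_l|^2\;,
\]
since the terms are martingale increments. By (c), at most $C_\theta T/h$ of the $\varphi_l$ are different from zero. This proves \eqref{mart}.
\end{proof}

We call \emph{visible} the variables $x_i\in D_0\times\bb R^\nu$ of the sites with $\sigma_i=0$, and the variables $(z_i,\zeta_i)$ of the trapped sites. Let $\mc L$ be the Liouville operator for the potentials $(U_*,V)$. By \eqref{V} and \eqref{Ustar}, for $k\le k_0$ it maps functions of the visible variables of $\Lambda_k$ to functions of the visible variables of $\Lambda_{k+1}$. Let $J_i$ be the reflection $\zeta_i\mapsto-\zeta_i$, and set
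\[
\mc SG=\sum_{i\in\Lambda\ \rm trapped}|\zeta_i|\,(G\circ J_i-G)\;.
\]

Suppose now that, along a sequence $T\to\infty$, we have states $\omega_T\in\mc G_n(U_T,V)$ and uniformly bounded functions $g_T$ which satisfy \eqref{eig} with $\lambda_T\to\lambda$, $|\lambda_T|\le n$. Project the complex measure $\bar g_T\one_\sigma\omega_T$ on the visible variables of $\Lambda_{k_0+1}$. By \eqref{cond}, the projections have densities dominated by a fixed Gaussian function. Along a subsequence they converge weakly in $L^1$ to a function $\rho$, dominated by the same Gaussian.

\begin{lemma}
\label{l:lim}
Let $k\le k_0$, and let $G$ be a smooth, compactly supported function of the visible variables of $\Lambda_k$. Then
\begin{equation}
\label{lim}
\int\rho\,(\mc L-\rmi\lambda)G=0\;,\qquad\int\rho\,\mc SG=0\;.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $G\circ J_i=G$ near $\zeta_i=0$ for each trapped $i$. Indeed, we can replace $\zeta_i$ by $\vartheta(\zeta_i)$, with $\vartheta$ smooth, odd, vanishing near $0$, and $0\le\vartheta'\le1$. The general case then follows by dominated convergence, letting $\vartheta'\to1$ on $\bb R\setminus\{0\}$. Thus there is $\theta>0$ such that
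\[
\varphi_i(t,x):=\rme^{-\rmi\lambda_Tt}\,(G\circ J_i-G)(x)
\]
vanishes unless $\theta\le|\zeta_i|\le1/\theta$. In this proof the constants also depend on $G$.

Consider a trajectory starting in $\mc B$ with $\one_\sigma=1$. Outside the passages of the trapped sites of $\Lambda$, the time derivative of $G$ is $\mc LG$. These passages are disjoint, and there are at most $CN$ of them. By (a) and the choice of $w$, the change of $\rme^{-\rmi\lambda_Tt}G$ during a passage of $i$ is $\kappa\varphi_i$, evaluated at its start, up to an error $C/(NT)$. Since $G$ and $\mc LG$ are bounded, we obtain
\begin{equation}
\label{dyn}
\bigg|\int_0^T\!\rme^{-\rmi\lambda_Tt}(\mc L-\rmi\lambda_T)G(x(t))\,\rmd t+\sum_i\sum_l\kappa_{i,l}\,\varphi_i(t_{i,l},x(t_{i,l}))\bigg|\le C\;,
\end{equation}
where $t_{i,l}$ and $\kappa_{i,l}$ refer to the passages of $i$. By \eqref{mart}, we can replace $\kappa_{i,l}$ by $h$ at a cost $C\sqrt T$ in $L^1(\omega_T)$.

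The resulting sums are Riemann sums. Let $Q$ be the total number of passages which have outcome $1$ and start with $\theta\le|\zeta_i|\le1/\theta$. By (c), and by \eqref{mart} applied to the indicator of this condition, $\omega_T(\one_{\mc B}\one_\sigma Q)\le CT$. We claim that
\begin{equation}
\label{riem}
\bigg|h\sum_l\varphi_i(t_{i,l},x(t_{i,l}))-\int_0^T\!|\zeta_i(t)|\,\varphi_i(t,x(t))\,\rmd t\bigg|\le C(1+hQ)\;.
\end{equation}
The total duration of all the passages is at most $C/T$, so the corresponding times can be neglected in the integral. We pair each term of the sum with the flight of $i$ which precedes it. Only the flights described in (c) contribute, and there are at most $CT/h$ of them. Each contributes at most $Ch$ to the sum and to the integral. We use this crude bound for the first and the last flight, and for the at most $Q$ flights during which another site makes a passage counted by $Q$.

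On each remaining flight, $\int|\zeta_i|\,\rmd t=h-2w$. Outside the passages of the other sites, $\varphi_i$ differs there from its final value by at most $CKh+CNo_w\le C/T$. Indeed, a passage of a site $j$ which is not counted by $Q$ either has outcome $0$ or starts where $\varphi_i\circ J_j=\varphi_i$. Each of these flights thus gives an error at most $Ch/T$, and \eqref{riem} follows.

We combine \eqref{dyn}, \eqref{mart}, and \eqref{riem}. Using the bound on $\omega_T(\mc B)$ and the boundedness of $\mc LG$ and $\mc SG$, we get
\[
\omega_T\bigg(\bigg|\frac1T\int_0^T\!\rme^{-\rmi\lambda_Tt}\,\Phi_t\big[\one_\sigma(\mc L-\rmi\lambda_T+\mc S)G\big]\,\rmd t\bigg|\bigg)\le\frac C{\sqrt T}\;.
\]
By \eqref{eig} and stationarity, $\omega_T(\bar g_T\,u)=\rme^{-\rmi\lambda_Tt}\omega_T(\bar g_T\,\Phi_tu)$ for every bounded $u$. Therefore
\begin{equation}
\label{forw}
\omega_T\big(\bar g_T\,\one_\sigma\,(\mc L-\rmi\lambda_T+\mc S)G\big)\to0\;.
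\end{equation}

Finally, let $I$ be the reversal of all the momenta. It preserves $\omega_T$, and $g_T\circ I$ satisfies \eqref{eig} with $-\lambda_T$. Moreover, $I$ commutes with $\mc S$ and anticommutes with $\mc L$. Applied to $g_T\circ I$ and $G\circ I$, \eqref{forw} gives
\[
\omega_T\big(\bar g_T\,\one_\sigma\,(-\mc L+\rmi\lambda_T+\mc S)G\big)\to0\;.
\]
The sum and the difference of the two limits are the identities \eqref{lim}.
\end{proof}

\subsection{Propagation of the symmetry}

\begin{lemma}
\label{l:prop}
Let $L\ge\max\{m,1\}$ and $k_0=10dL$. Suppose that the pattern $\sigma$ has a trapped site in $\Lambda_L$ and none in $\Lambda_m$. Then \eqref{lim} implies $\int\rho\,f=0$.
\end{lemma}

\begin{proof}
Let $\rho_k$ be the marginal of $\rho$ on the visible variables of $\Lambda_k$. The second identity in \eqref{lim} says that $\sum_i|\zeta_i|(\rho_{k_0}\circ J_i-\rho_{k_0})=0$. Multiplying by $\bar\rho_{k_0}$ and integrating, we get
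\[
\sum_i\int|\zeta_i|\,|\rho_{k_0}\circ J_i-\rho_{k_0}|^2=0\;.
\]
Hence $\rho_{k_0}$ is even in each $\zeta_i$. The first identity says that, in the sense of distributions,
\begin{equation}
\label{liou}
(\mc L_k+\rmi\lambda)\rho_k+\sum_{a'}\partial_{p_{a'}}\jmath_{a'}=0\;,\qquad k\le k_0\;.
\end{equation}
Here $\mc L_k$ is the Liouville operator of $\Lambda_k$ without the bonds leaving it, and $a'$ runs over the visible indices on the boundary of $\Lambda_k$. The function $\jmath_{a'}$ is obtained by multiplying $\rho_{k+1}$ by the force which these bonds exert on $a'$ and integrating over the sites outside $\Lambda_k$.

Let $\mc U$ be the potential energy for $(U_*,V)$, as a function of the visible positions. For $i\in\Lambda_L$, the terms of $\mc U$ which contain $q_i^1$ are of three kinds: polynomials, a function of $q_i^1$ alone, and terms $\varepsilon\psi(v\cdot q)$. By \eqref{V} and \eqref{Ustar}, the linear forms $v\cdot q$ which occur are
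\begin{itemize}
\item $\ell_\alpha\cdot q_i$, for all $\alpha$, if $\sigma_i=0$;
\item $\ell_\alpha\cdot(q_i-q_j)$, for all $\alpha$, if $j$ is a neighbor of $i$ and $\sigma_i=\sigma_j=0$;
\item $q_i^1-q_j^1$, if $j$ is a neighbor of $i$ and one of the two is trapped.
\end{itemize}
Let $\mc V_i$ be the set of these vectors $v$. They are distinct, and each has component $1$ in the direction $(i,1)$.

Fix a trapped site $i_0\in\Lambda_L$ and set $o=(i_0,1)$. Let $\mc O$ be the open set where $p_o\ne0$ and where, for each $i\in\Lambda_L$, the numbers $v\cdot q$, $v\in\mc V_i$, are distinct. Its complement has measure zero. For $L+2\le k\le k_0$, let $\mc A_k$ be the set of smooth vector fields $X$ on $\mc O$ which involve only the visible variables of $\Lambda_{L+1}$ and satisfy $X\rho_k=0$ on $\mc O$ in the sense of distributions. Each $\mc A_k$ is closed under commutators and under multiplication by smooth functions of those variables, and $\mc A_{k+1}\subset\mc A_k$.

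We identify an index with the corresponding unit vector. For a vector $u$ in the visible directions, possibly depending on the positions, define
\[
X_u=u\cdot\nabla_p-\frac{u\cdot p}{p_o}\,\partial_{p_o}\;,\qquad Z_u=u\cdot\nabla_q-\frac{u\cdot\nabla\mc U}{p_o}\,\partial_{p_o}\;.
\]
These fields move a momentum or a position and let $p_o$ compensate the change in energy. Note that $X_o=0$. We can write $\mc L=\mc L'+p_oZ_o$, where $\mc L'$ does not involve $p_o$. For constant $u$, and $u'$ depending only on the positions, a direct computation gives
\begin{equation}
\label{br}
\begin{gathered}
{[X_u,\mc L']}=Z_u\quad\text{if }u\perp o\;,\qquad [Z_u,\mc L']=-X_{D^2\mc U\,u}\;,\\
[Z_u,X_{u'}]=X_{(u\cdot\nabla_q)u'}\;.
\end{gathered}
\end{equation}

For $k<k_0$, the functions $\rho_k$ and $\jmath_{a'}$ are even in $p_o$. The odd part of \eqref{liou} is then $p_oZ_o\rho_k=0$, so that $Z_o\in\mc A_{k_0-1}$.

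Next, let $X\in\mc A_{k+1}$ with $L+2\le k<k_0$. Since $X$ does not involve the boundary of $\Lambda_k$ or the sites outside it, it commutes with $\partial_{p_{a'}}$ and annihilates $\jmath_{a'}$. Applying $X$ to \eqref{liou} gives $[X,\mc L]\rho_k=0$. As $[X,p_oZ_o]\in\mc A_k$, we obtain the rule
\begin{equation}
\label{rule}
X\in\mc A_{k+1}\quad\Longrightarrow\quad[X,\mc L']\in\mc A_k\;,
\end{equation}
provided that this commutator involves only the sites of $\Lambda_{L+1}$. This will always be the case below.

Suppose that $X_u,Z_u\in\mc A_k$ for $u=(i,1)$, with $i\in\Lambda_L$. We know this for $u=o$ and $k=k_0-1$. By \eqref{br} and \eqref{rule}, $X_{D^2\mc U\,u}\in\mc A_{k-1}$. We now commute repeatedly with $Z_u$, which does not lower the index. After enough derivatives the polynomial terms disappear, while the function of $q_i^1$ alone contributes a multiple of $X_u$. Thus, for some $r_0$,
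\begin{equation}
\label{sys}
\sum_{v\in\mc V_i}\psi^{(r)}(v\cdot q)\,X_v\in\mc A_{k-1}\qquad\forall\,r\ge r_0\;.
\end{equation}

At each point of $\mc O$, the sequences $\{\psi^{(r)}(v\cdot q)\}_{r\ge r_0}$, $v\in\mc V_i$, are linearly independent. Indeed, a linear relation with coefficients $c_v$ makes $t\mapsto\sum_vc_v\psi(v\cdot q+t)$ a polynomial. This polynomial vanishes at infinity, so it is zero, and distinct translates of a Gaussian are linearly independent. Near each point of $\mc O$ we can therefore solve finitely many of the relations \eqref{sys} for the $X_v$, with smooth coefficients. Hence
\[
X_v\in\mc A_{k-1}\qquad\forall\,v\in\mc V_i\;.
\]

The form $q_i^1-q_j^1$ occurs for every neighbor $j$ of $i$. So $X_{(j,1)}\in\mc A_{k-1}$, and for $j\in\Lambda_L$ we get $Z_{(j,1)}\in\mc A_{k-2}$ from \eqref{br} and \eqref{rule}. Our assumption has thus passed from $i$ to $j$, with $k$ lowered by $2$. Moreover, if $\sigma_i=0$ then $X_{(i,\alpha)}\in\mc A_{k-1}$ for all $\alpha$, because the $\ell_\alpha$ form a basis.

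Every site of $\Lambda_L$ is reached from $i_0$ in at most $2dL$ steps, and $k_0-4dL-2\ge L+2$. For the two indices $a,b$ which define $f=\mc R_{ab}G_0$ we conclude that
\[
\mc R_{ab}=p_bX_a-p_aX_b\in\mc A_{L+2}\;.
\]
Since $\mc R_{ab}$ is divergence free, $\int\rho\,\mc R_{ab}(\tilde\chi G_0)=0$ for every smooth cutoff $\tilde\chi$ which makes $\tilde\chi G_0$ a test function on $\mc O$ in the visible variables of $\Lambda_{L+2}$. The set $\mc O$ puts no condition on $p_a,p_b$. We can thus take $\tilde\chi$ independent of these two variables and let it increase to $1$ almost everywhere. This gives $\int\rho\,f=0$.
\end{proof}

\subsection{Conclusion}
\label{sec:5.5}
Suppose that $(U_T,V)\in\mc N_{n,f}$ for all large $T$. By \eqref{bad2} there are states $\omega_T\in\mc G_n(U_T,V)$ and numbers $\lambda_T\in[-n,n]$ such that $g_T=\Pi_{\lambda_T}f$ satisfies
\begin{equation}
\label{contra}
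\omega_T(\bar g_Tf)\ge\frac1n\;.
\end{equation}
Being a limit of time averages of $f$, the function $g_T$ is bounded by $\|f\|_\infty$. We pass to a subsequence along which $\lambda_T$ converges and the inverse temperatures tend to some $\beta\in[1/n,n]$. Set
\[
\varrho=\rme^{-\beta A}\le\rme^{-A/n}\;,\qquad L=\big\lceil\varrho^{-3/(2d)}\big\rceil\;,\qquad k_0=10dL\;.
\]
If $A$ is large, then $L\ge\max\{m,1\}$.

As $T\to\infty$ we have $E\to\infty$ and $w/h\to0$, so the one-body Boltzmann factors converge in $L^1(\bb R^\nu)$ to $\rme^{-\beta U_*}$. By \eqref{cond}, the probability that $q_i$ lies in none of the three cubes tends to zero. For large $T$, the conditional probability that $q_i\in D_+\cup D_-$, given all the other oscillators, lies between $c\varrho$ and $C\varrho$, with $c,C$ independent of $A$. Therefore:
\begin{itemize}
\item no site of $\Lambda_L$ is trapped with probability at most $\exp(-c\varrho L^d)\le\exp(-c\varrho^{-1/2})$;
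\item two adjacent sites of $\Lambda_{k_0+1}$ are trapped with probability at most $CL^d\varrho^2\le C\varrho^{1/2}$;
\item some site of $\Lambda_m$ is trapped with probability at most $C\varrho$.
\end{itemize}
Outside these events, and one of vanishing probability, the configuration realizes one of the finitely many patterns $\sigma$ covered by Lemma \ref{l:prop}. By Lemmas \ref{l:lim} and \ref{l:prop}, along a further subsequence $\omega_T(\bar g_T\one_\sigma f)\to0$ for each of them. From \eqref{contra} we obtain
\[
\frac1n\le\|f\|_\infty^2\Big[\exp\big(-c\,\rme^{A/2n}\big)+C\,\rme^{-A/2n}\Big]\;,
\]
with $c,C$ independent of $A$. This is false if $A$ has been chosen large enough. Hence $(U_T,V)\notin\mc N_{n,f}$ for some large $T$. This proves Proposition \ref{p:main} and completes the proof of Theorem \ref{t:2}.

\begin{thebibliography}{99}

\small

\bibitem{AGL} M. Aizenman, S. Goldstein and J.L. Lebowitz, Ergodic properties of an infinite one dimensional hard rod system, {\em Comm. Math. Phys. \bf 39}:289--301 (1975).

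\bibitem{B} M. Biskup, Reflection positivity and phase transitions in lattice spin models, in {\em Methods of contemporary mathematical statistical physics}, Lecture Notes in Mathematics, \textbf{1970}, Springer, Berlin, 2009.

\bibitem{BCDM} P. Butt\`a, E. Caglioti, S. Di Ruzza and C. Marchioro, On the propagation of a perturbation in an anharmonic system, {\em J. Stat. Phys. \bf 127}:313--325 (2007).

\bibitem{BM} P. Butt\`a and C. Marchioro, Dynamics of infinite classical anharmonic crystals, arXiv:1602.01294 (2016).

\bibitem{CLO} G. Canestrari, C. Liverani and S. Olla, Heat equation from a deterministic dynamics, arXiv:2310.13338.

\bibitem{CE} N. Cuneo and J.-P. Eckmann, Controlling general polynomial networks, {\em Comm. Math. Phys. \bf 328}:1255--1274 (2014).

\bibitem{EPR} J.-P. Eckmann, C.-A. Pillet and L. Rey-Bellet, Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures, {\em Comm. Math. Phys. \bf 201}:657--697 (1999).

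\bibitem{FFL} J. Fritz, T. Funaki and J.L. Lebowitz, Stationary states of random Hamiltonian systems, {\em Probab. Theory Related Fields \bf 99}:211--236 (1994).

\bibitem{G} G. Gallavotti, Divergences and the approach to equilibrium in the Lorentz and the wind-tree models, {\em Phys. Rev. \bf 185}:308--322 (1969).

\bibitem{Ge} H.-O. Georgii, {\em Gibbs measures and phase transitions}, 2nd edition, De Gruyter, Berlin, 2011.

\bibitem{H} E. Hopf, On causality, statistics and probability, {\em J. Math. and Phys. \bf 13}:51--102 (1934).

\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie, Ergodicity of billiard flows and quadratic differentials, {\em Ann. of Math. \bf 124}:293--311 (1986).

\bibitem{LL} O.E. Lanford and J.L. Lebowitz, Time evolution and ergodic properties of harmonic systems, in {\em Dynamical systems, theory and applications}, Lecture Notes in Physics, \textbf{38}, Springer, Berlin, 1975.

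\bibitem{LLL} O.E. Lanford, J.L. Lebowitz and E.H. Lieb, Time evolution of infinite anharmonic systems, {\em J. Stat. Phys. \bf 16}:453--461 (1977).

\bibitem{LO} C. Liverani and S. Olla, Ergodicity in infinite Hamiltonian systems with conservative noise, {\em Probab. Theory Related Fields \bf 106}:401--445 (1996).

\bibitem{LZ} T.J. Lyons and W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, {\em Ast\'erisque \bf 157--158}:249--271 (1988).

\bibitem{MPP} C. Marchioro, A. Pellegrinotti and M. Pulvirenti, On the dynamics of infinite anharmonic systems, {\em J. Math. Phys. \bf 22}:1740--1745 (1981).

\bibitem{MPPT} C. Marchioro, A. Pellegrinotti, M. Pulvirenti and L. Triolo, Velocity of a perturbation in infinite lattice systems, {\em J. Stat. Phys. \bf 19}:499--510 (1978).

\bibitem{MM} L. Markus and K.R. Meyer, Generic Hamiltonian dynamical systems are neither integrable nor ergodic, {\em Mem. Amer. Math. Soc. \bf 144} (1974).

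\bibitem{OVY} S. Olla, S.R.S. Varadhan and H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, {\em Comm. Math. Phys. \bf 155}:523--560 (1993).

\bibitem{OU} J.C. Oxtoby and S.M. Ulam, Measure-preserving homeomorphisms and metrical transitivity, {\em Ann. of Math. \bf 42}:874--920 (1941).

\bibitem{PR} G. Pozzoli and R. Raqu\'epas, On the conservation of specific energy and entropy in infinite anharmonic systems, arXiv:2603.17338 (2026).

\bibitem{VS} K.L. Volkovyskii and Ya.G. Sinai, Ergodic properties of an ideal gas with an infinite number of degrees of freedom, {\em Funct. Anal. Appl. \bf 5}:185--187 (1971).

\end{thebibliography}
\end{document}
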